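\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\setlist[enumerate]{label=(\alph*)}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hull}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{observation}[thm]{Observation}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\newtheorem*{thmI}{Theorem I}
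\newtheorem*{thmII}{Theorem II}
\newtheorem*{cor*}{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Linear Groups and the Cherlin--Zilber Conjecture]{Linear Groups, Characteristic Polynomials, and the Cherlin--Zilber Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be a field of finite Morley rank and characteristic zero. The Cherlin--Zilber conjecture predicts that an infinite simple definable subgroup of $\GL_n(K)$ is Zariski closed. By counting characteristic polynomials we prove this whenever the Zariski closure is a classical group or has type $G_2$. As a consequence, the conjecture holds for all definable subgroups of $\GL_n(K)$ with $n\leq 25$, and for arbitrary $n$ when the Morley rank of the group is not divisible by $13$, $19$ or $31$. The four types $F_4$, $E_6$, $E_7$ and $E_8$ remain open.
\end{abstract}

\maketitle

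\section*{Introduction}

In a structure of finite Morley rank every non-empty definable set $X$ has a dimension $\rk X\in\mathbb N$, which generalizes the dimension of an algebraic variety. By a field of finite Morley rank we mean an infinite field $K$, possibly equipped with further relations, which is such a structure. Definable will always mean definable with parameters. The field $K$ is algebraically closed, but its definable sets need not be constructible. For example, there are such fields of characteristic zero in which $K^\times$ has an infinite proper definable subgroup \cite{BHMW}. Cherlin \cite{Ch} and Zilber \cite{Zil} proposed that simple groups are more rigid:

\begin{conjA}[Cherlin--Zilber]
An infinite simple group of finite Morley rank is isomorphic to an algebraic group over an algebraically closed field.
\end{conjA}

This is known for groups containing an infinite elementary abelian $2$-group \cite{ABC} and for groups of rank at most three \cite{Ch,Fr}. Poizat \cite{Po1} proved it for definable subgroups of $\GL_n(K)$ when $K$ is a field of finite Morley rank and positive characteristic. In characteristic zero, his work left the following case of Conjecture A open.

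\begin{conjB}
Let $K$ be a field of finite Morley rank and characteristic zero. Then every infinite simple definable subgroup of $\GL_n(K)$ is Zariski closed.
\end{conjB}

Conjecture B holds for $n=2$, see \cite{Po1,MP}. For general $n$, it is known that a counterexample consists of semisimple elements and that its solvable subgroups are virtually abelian \cite{Po1}, see also \cite{Mu}. Borovik and Burdges \cite{BoBu} showed that it has no involutions. To our knowledge, $A_1$ is the only type that had been excluded for its Zariski closure.

A counterexample of least rank is a so-called bad group. It is the union of the conjugates of one abelian subgroup, cf.\ \cite[Chapter 13]{BN}. Von Puttkamer and Wu \cite{vPW} met a similar covering condition in their work on classifying spaces. They showed that a finitely generated linear group which is not virtually solvable cannot be covered by the conjugates of finitely many virtually cyclic subgroups, because by \cite{BCLM} it has more characteristic polynomials than these subgroups can supply. We adopt their idea of counting characteristic polynomials, with Morley rank in the place of word growth. Recall that a connected semisimple group is almost simple if its root system is irreducible.

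\begin{thmI}[\ref{thm-dense}]
Let $K$ be a field of finite Morley rank and characteristic zero, and let $\bG$ be an almost simple algebraic group of type $A_r$, $B_r$, $C_r$, $D_r$ or $G_2$. Then the only Zariski dense definable subgroup of $\bG(K)$ is $\bG(K)$ itself.
\end{thmI}

It follows that, away from the four remaining types, a definable linear group can fail to be algebraic only through a commutative quotient, as in the example of \cite{BHMW}.

\begin{thmII}[\ref{thm-linear}]
Let $K$ be as above, let $G\leq\GL_n(K)$ be definable, and let $\bG$ be the identity component of its Zariski closure. If $\bG$ has no simple quotient of type $F_4$, $E_6$, $E_7$ or $E_8$, then $G$ contains $[\bG,\bG]$. This always applies when $n\leq 25$.
\end{thmII}

\begin{cor*}[\ref{cor-simple}]
Conjecture B holds for $n\leq 25$. For arbitrary $n$, it holds for all groups whose Morley rank is divisible by none of $13$, $19$ and $31$.
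\end{cor*}

We do not prove Conjecture B in full. Our argument needs a representation with at most $2h-2$ distinct weights, where $h$ is the Coxeter number. The types $F_4$, $E_6$, $E_7$ and $E_8$ have no non-trivial representation of this kind, see Remark \ref{rem-exceptional}.

Let us describe the proof of Theorem I. A dense definable subgroup $G$ meets some maximal torus in a dense subgroup $T$, and the characteristic polynomial of a generic element $g\in G$ has rank $\rk T$. In contrast to \cite{vPW}, this count alone gives no contradiction. We therefore count the characteristic polynomials of several elements $t_1g,t_2g,\ldots$ of the coset $Tg$ at once. Any $h$ of them are independent, whereas the traces of at most $2h-1$ of them satisfy a linear relation. Cutting this relation in two produces a commutative algebraic group, and varying the $t_j$ shows that it is a vector group. This forces $\rk G=\dim\bG\cdot\rk K$.

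Our main tools are the Larsen--Pink inequality \cite{LP}, in the form due to Hrushovski and Wagner \cite{HW}, and Hrushovski's group configuration theorem. The balanced fields of Section \ref{sec-balanced} are a variant of the coherent tuples of Hrushovski \cite{Hr} and Bays--Breuillard \cite{BaBr}. Relations between traces were used by Helfgott \cite{He} to pass from finite subsets of $\SL_2$ and $\SL_3$ to additive structure in the field.

\section{Fields of Finite Morley Rank and the Larsen--Pink Inequality}\label{sec-basic}

In this section we collect the facts from model theory that we need, and then compare Morley rank with algebraic dimension inside a Zariski dense subgroup. None of this material is new. From now on $K$ is a field of finite Morley rank and characteristic zero, and varieties are identified with their $K$-points.

Our theorems are not affected by passing to an elementary extension. So we assume that $K$ is sufficiently saturated and strongly homogeneous, and that all parameter sets are small. We fix an $\aleph_1$-saturated elementary substructure $k$ over which the given groups are defined. For a finite tuple $a$ and a set $A$, we write $\rk(a/A)$ for the least rank of an $A$-definable set containing $a$, and $\td(a/A)$ for the transcendence degree of $a$ over the field generated by $A$. We call $a$ \emph{independent} from $B$ over $A$ if $\rk(a/AB)=\rk(a/A)$, and \emph{free} from $B$ over $A$ if $\td(a/AB)=\td(a/A)$. When no base is mentioned, the base is $k$.

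The following facts can be found in \cite[Chapters 1--3]{Po2}.

\begin{prop}\label{facts}
\leavevmode
\begin{enumerate}
\item The field $K$ is algebraically closed, and $\rk V=\dim V\cdot\rk K$ for every variety $V$.
\item We have $\rk(ab/A)=\rk(a/Ab)+\rk(b/A)$.
\item The type over $k$ of an independent sequence is determined by the types over $k$ of its terms.
\item A definable group has a smallest definable subgroup of finite index. If a $k$-definable group $G$ is equal to this subgroup, then $G$ is called connected, and all $g\in G$ with $\rk(g/k)=\rk G$ have the same type over $k$. These elements are called generic.
\item Every definable subgroup of $(K^n,+)$ is a $K$-linear subspace.
\end{enumerate}
\end{prop}

\begin{lem}[\cite{Zie}]\label{ziegler}
Let $M$ be an elementary substructure of a structure of finite Morley rank, and let $a,a'$ be elements of an $M$-definable commutative group. Suppose that $a$, $a'$ and $a+a'$ are pairwise independent over $M$. Then there is a connected $M$-definable subgroup $N$ such that each of $a$ and $a'$ is generic over $M$ in an $M$-definable coset of $N$.
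\end{lem}

We will also apply this lemma to $K$ as a pure field. Then $M$ can be any algebraically closed subfield, and independent means free.

The next result concerns pure fields only. It is the abelian case of Hrushovski's group configuration theorem, see \cite[Appendix C]{BHM} and \cite[Appendix A]{BaBr}. Among the seven non-empty subsets of $\{1,2,3\}$, we call three \emph{collinear} if one of them is the disjoint union of the other two.

\begin{thm}\label{configuration}
For each non-empty $S\subseteq\{1,2,3\}$ let $E_S$ be an algebraically closed subfield of $K$ containing $k$, of transcendence degree $z$ over $k$. Suppose that in each collinear triple every field is algebraic over the compositum of the other two, and that each of the other triples is free. Then there are a connected commutative algebraic group $\bH$ over $k$ of dimension $z$ and free Zariski generic points $a_1,a_2,a_3\in\bH$ such that $E_S$ is the algebraic closure of $k(\sum_{i\in S}a_i)$ for every $S$.
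\end{thm}

For the rest of this section, $\bG$ is a simply connected almost simple group of dimension $D$, rank $r$ and Coxeter number $h$. Recall that $D=r(h+1)$. Let $G\leq\bG$ be a Zariski dense definable subgroup, and put
$$\rho=\frac{\rk G}{D}.$$
Theorem I amounts to the equality $\rho=\rk K$. We include a proof of the Larsen--Pink inequality since it is short.

\begin{lem}[\cite{LP,HW}]\label{larsen-pink}
For every non-empty closed subvariety $V\subseteq\bG$ meeting $G$ we have $\rk(G\cap V)\leq\rho\dim V$. For every finite tuple $\bar g$ of elements of $G$ and every $A\supseteq k$ we have
$$\rk(\bar g/A)\leq\rho\,\td(\bar g/A).$$
\end{lem}

\begin{proof}
Let $\sigma$ be the maximum of $\rk(G\cap V)/\dim V$ over all irreducible closed $V$ of positive dimension. Then $\rk(g/A)\leq\sigma\td(g/A)$ for $g\in G$, and the same holds for tuples by Proposition \ref{facts}(b). So it suffices to show that $\sigma=\rho$.

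Choose $V$ of largest dimension attaining $\sigma$. Let $x\in G$, and let $A\supseteq k$ be an algebraically closed field over which $V$ and $x$ are defined. Take $a\in G\cap V$ and $a'\in G\cap xV$ of maximal rank and independent over $A$. Then
$$2\sigma\dim V=\rk(aa'/A)+\rk(a/A,aa')\leq\sigma\td(a,a'/A)\leq2\sigma\dim V,$$
where $aa'$ is the product in $G$. So equality holds throughout. Thus $aa'$ is a Zariski generic point of $W=\overline{VxV}$, and $W$ attains $\sigma$. By the choice of $V$ we get $\dim W=\dim V$, and hence $vxV=W$ for every $v\in V$.

Therefore the closed subgroup $\{g\in\bG\mid gV=V\}$ contains $x^{-1}V^{-1}Vx$ for every $x\in G$, and by density for every $x\in\bG$. So it contains an infinite normal subgroup and is equal to $\bG$. Thus $V=\bG$ and $\sigma=\rho$.
\end{proof}

\begin{lem}\label{torus}
There is a maximal torus $\bT$ defined over $k$ such that $T=G\cap\bT$ is Zariski dense in $\bT$. Moreover, $\rk G=(h+1)\rk T$.
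\end{lem}

\begin{proof}
By density, $G$ contains a regular semisimple element $g$, which we may take to be defined over $k$. Its centralizer in $\bG$ is a maximal torus $\bT$, and its conjugacy class in $\bG$ is closed of dimension $D-r$. By Lemma \ref{larsen-pink} we have $\rk T\leq\rho r$ and $\rk(g^G)\leq\rho(D-r)$. These two ranks add up to $\rk G=\rho D$, so $\rk T=\rho r$. By the same lemma, $T$ lies in no proper closed subvariety of $\bT$.
\end{proof}

\section{Characteristic Polynomials along a Coset of a Torus}\label{sec-algebraic}

This section is purely algebraic. We keep $\bG$, and let $\bT$ be a maximal torus. Let $\alpha_1,\ldots,\alpha_r$ be simple roots, $\omega_1,\ldots,\omega_r$ the fundamental weights, and $\chi_i$ the character of the irreducible representation $V_i$ of highest weight $\omega_i$. We call
$$\chi(g)=(\chi_1(g),\ldots,\chi_r(g))\in K^r$$
the \emph{characteristic polynomial} of $g$. For $\SL_{r+1}$ it lists, up to sign, the coefficients of the usual one. Every character of $\bG$ is a polynomial in $\chi$ with integer coefficients.

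The principal minors in the next proof are those which Yang and Zelevinsky \cite{YZ} attach to a Coxeter element.

\begin{lem}\label{dominant}
There is a dense open subset $\Omega\subseteq\bT^h$ such that for $(t_1,\ldots,t_h)\in\Omega$ the morphism
$$\bG\to K^{hr},\qquad g\mapsto(\chi(t_1g),\ldots,\chi(t_hg))$$
is dominant.
\end{lem}

\begin{proof}
Let $c=s_1\cdots s_r$ be the product of the simple reflections, and let $n\in N_{\bG}(\bT)$ represent $c^{-1}$. Let $\Omega$ be the open set of tuples for which the $hr$ functions $g\mapsto\chi_i(t_jg)$ have linearly independent differentials at $n$. We have to show that $\Omega$ is not empty.

We have $c\omega_i=\omega_i-\theta_i$, where $\theta_i=s_1\cdots s_{i-1}\alpha_i$. By \cite[VI.1.11, Proposition 33]{Bo}, applied to $c^{-1}$, the roots $c^j\theta_i$ with $1\leq i\leq r$ and $1\leq j\leq h$ are pairwise distinct.

Fix $i$ and $j$, and put $\mu=c^j\omega_i$ and $\beta=c^j\theta_i$, so that $c\mu=\mu-\beta$. The weights $\mu$ and $c\mu$ have multiplicity one in $V_i$. Let $v_\mu$ and $v_{c\mu}$ be weight vectors, and let $\Delta_{ij}(g)$ be the coefficient of $v_\mu$ in $gv_\mu$. Then $\Delta_{ij}(ng)$ is a fixed non-zero multiple of the coefficient of $v_{c\mu}$ in $gv_\mu$. As $\mu$ and $\mu-\beta$ have the same length, $\langle\mu,\beta^\vee\rangle=1$, so the root space of $-\beta$ does not annihilate $v_\mu$. Hence the differential of $g\mapsto\Delta_{ij}(ng)$ at the identity is a non-zero multiple of the coordinate along this root space. It follows that the $\Delta_{ij}$ have linearly independent differentials at $n$.

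Now let $\eta$ be a strictly dominant cocharacter and put $t_j(s)=(c^j\eta)(s)$ for $s\in K^\times$. Among the weights $\nu$ of $V_i$, the number $\langle\nu,c^j\eta\rangle$ is maximal only for $\nu=c^j\omega_i$. Therefore
$$s^{-\langle\omega_i,\eta\rangle}\chi_i(t_j(s)g)$$
is a polynomial in $s^{-1}$ with constant term $\Delta_{ij}(g)$. Thus $(t_1(s),\ldots,t_h(s))\in\Omega$ for all but finitely many $s$.
\end{proof}

On the other hand, sufficiently many traces along a coset are linearly dependent. Let $V$ be a representation of $\bG$ with character $\tr_V$, and let $\mu_1,\ldots,\mu_m$ be its distinct weights. For $t=(t_1,\ldots,t_{m+1})\in\bT^{m+1}$ and $1\leq j\leq m+1$ put
$$\lambda_j(t)=(-1)^j\det\big(\mu_l(t_i)\big)_{i\neq j,\ 1\leq l\leq m}.$$

\begin{lem}\label{relation}
For all $t\in\bT^{m+1}$ and $g\in\bG$ we have
$$\sum_{j=1}^{m+1}\lambda_j(t)\tr_V(t_jg)=0.$$
The functions $\lambda_1,\ldots,\lambda_m$ on $\bT^{m+1}$ are linearly independent.
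\end{lem}

\begin{proof}
Expanding a determinant with a repeated column gives $\sum_j\lambda_j(t)\mu_l(t_j)=0$ for each $l$. So $\sum_j\lambda_j(t)t_j$ acts as zero on $V$, which proves the first claim.

For the second, fix $i\leq m$ and restrict to the tuples with $t_{m+1}=t_i$. There $\lambda_j$ vanishes for every $j\leq m$ with $j\neq i$, while $\lambda_i=\pm\det(\mu_l(t_j))_{j,l\leq m}$. The latter is not identically zero, since distinct characters of $\bT$ are linearly independent.
\end{proof}

\begin{observation}\label{few-weights}
If $\bG$ is of classical type or of type $G_2$, then it has a representation $V$ whose number $m$ of distinct weights satisfies
\begin{equation}\label{eq-weights}
h\leq m\leq2h-2.
\end{equation}
\end{observation}

Indeed, the natural representations give the following values.
$$
\begin{array}{c|ccccc}
 & A_r\ (r\geq1) & B_r\ (r\geq2) & C_r\ (r\geq3) & D_r\ (r\geq4) & G_2\\ \hline
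h & r+1 & 2r & 2r & 2r-2 & 6\\
m & r+1 & 2r+1 & 2r & 2r & 7
\end{array}
$$

\section{Balanced Fields and Sums of Traces}\label{sec-balanced}

In this section we study the subfields of $K$ on which Morley rank and transcendence degree are proportional, with factor $\rho$. Afterwards we use Section \ref{sec-algebraic} to show that certain sums of traces lie in unexpectedly small fields of this kind. We keep $\bG$, $G$, $\rho$ and $T\leq\bT$ from Section \ref{sec-basic}, and we assume that $G$ is connected.

\subsection{Balanced Fields}
Until the end of the proof of Theorem \ref{thm-dense}, a \emph{subfield} means an algebraically closed subfield of $K$ which contains $k$ and has finite transcendence degree over $k$. We write $[a]$ for the smallest subfield over which a point or tuple $a$ is defined, and $EE'$ for the smallest subfield containing $E$ and $E'$. For $E=[a]$ we put
$$\dim E=\td(a/k),\qquad\delta(E)=\rho^{-1}\rk(a/k).$$
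These numbers do not depend on the choice of $a$. We also write $\dim(E/E')=\dim EE'-\dim E'$, and likewise for $\delta$.

\begin{defn}
A subfield $E$ is \emph{balanced} if $\delta(E)=\dim E$. It is a \emph{$G$-field} if $E=[\bar g]$ for a finite tuple $\bar g$ of elements of $G$.
\end{defn}

Both notions are invariant under the automorphisms of the structure $K$ that fix $k$. Lemma \ref{larsen-pink} says that
\begin{equation}\label{eq-lp}
\delta(F/E)\leq\dim(F/E)\qquad\text{for every $G$-field $F$ and every subfield $E$.}
\end{equation}
In particular, $n$ independent generic elements of $G$ are free Zariski generic points of $\bG$, and they generate a balanced $G$-field of dimension $nD$.

\begin{lem}\label{lattice}
Let $F$ be a balanced $G$-field.
\begin{enumerate}
\item Every subfield $E\subseteq F$ satisfies $\delta(E)\geq\dim E$. Hence every $G$-field contained in $F$ is balanced.
\item If $E,E'\subseteq F$ are balanced, then so is $EE'$.
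\item If $E,E'\subseteq F$ are balanced, then so is $E\cap E'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Subtract \eqref{eq-lp} from $\delta(F)=\dim F$. For a $G$-field, the opposite inequality is \eqref{eq-lp} over $k$.

(b) Let $F'$ be an image of $F$ under an automorphism fixing $E$ pointwise, chosen independent from $E'$ over $E$. Then
$$\delta(E/E')+\delta(F/E)=\delta(F'/E')\leq\dim(F'/E')\leq\dim(E/E')+\dim(F/E).$$
Since $\delta(F/E)=\dim(F/E)$, we get $\delta(E/E')\leq\dim(E/E')$. So $\delta(EE')\leq\dim EE'$, and (a) gives equality.

(c) Put $I=E\cap E'$. Call a subfield $F'$ admissible if it is the image of $F$ under an automorphism fixing $I$ pointwise and $FF'$ is balanced. For example, $F$ is admissible. Choose an admissible $F'$ with $\dim(F'/F)$ maximal.

We claim that $F'$ is free from $F$ over $E$. Let $\tau$ be an automorphism fixing $E$ pointwise such that $F''=\tau F$ is independent from $FF'$ over $E$. Using \eqref{eq-lp} in the last step, we have
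$$\delta(F''/FF')=\delta(F''/E)=\dim(F''/E)\geq\dim(F''/FF')\geq\delta(F''/FF').$$
So $FF'F''$ is a balanced $G$-field, and $F''$ is free from $FF'$ over $E$. By (a) the $G$-field $F''F'$ is balanced, which shows that $\tau^{-1}F'$ is admissible. By maximality,
$$\dim(F'/E)=\dim(F'/F'')=\dim(\tau^{-1}F'/F)\leq\dim(F'/F).$$
This proves the claim. In the same way $F'$ is free from $F$ over $E'$.

Write $F'=[\bar g]$, and let $W$ be the Zariski locus of $\bar g$ over $F$. We have shown that $W$ is defined over $E$ and over $E'$. So its minimal field of definition lies in $I$, and $F'$ is free from $F$ over $I$. Since $I\subseteq F\cap F'$, we conclude that
$$\delta(I)\leq\delta(F)+\delta(F')-\delta(FF')=\dim F+\dim F'-\dim FF'=\dim I.$$
Now (a) applies once more.
\end{proof}

The next lemma is our count of characteristic polynomials.

\begin{lem}\label{count}
If $g\in G$ is generic, then $[\chi(g)]$ is balanced of dimension $r$.
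\end{lem}

\begin{proof}
The element $g$ is Zariski generic in $\bG$. So $\dim[\chi(g)]=r$, and the centralizer of $g$ in $\bG$ has dimension $r$. By Lemma \ref{larsen-pink}, the class $g^G$ has rank at least $\rho(D-r)$. Choose $g'\in g^G$ of maximal rank over $k$ and $g$. As $\chi(g')=\chi(g)$, we have
$$\rk(\chi(g)/k)=\rk(g'/k)-\rk(g'/k,\chi(g))\leq\rho D-\rho(D-r)=\rho r.$$
Lemma \ref{lattice}(a), applied in $[g]$, gives equality.
\end{proof}

\subsection{Sums of Traces}\label{subsec-sums}
We now assume that $\bG$ has a representation $V$ satisfying \eqref{eq-weights}. Fix independent generic elements $b_1,b_2,\ldots$ of $G$ and put $X_i=\tr_V(b_i)$. The $X_i$ are algebraically independent over $k$.

A \emph{trace sum} is a finite $k$-linear combination of the $X_i$. Trace sums are \emph{disjoint} if no $X_i$ occurs in two of them. A \emph{copy} of a trace sum is its image under a permutation of the indices.

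\begin{defn}
The \emph{hull} $\hull{x}$ of a trace sum $x$ is the smallest balanced subfield that contains $x$ and lies in $[b_1,\ldots,b_n]$ for some $n$. We put $d(x)=\dim\hull{x}$.
\end{defn}

The hull exists by Lemma \ref{lattice}(c). We will use three of its properties without further comment. First, $\hull{x}$ lies in the subfield generated by those $b_i$ for which $X_i$ occurs in $x$, so disjoint trace sums have free hulls. Second, if $x$ is a $k$-linear combination of $x_1,\ldots,x_l$, then $\hull{x}\subseteq\hull{x_1}\cdots\hull{x_l}$ by Lemma \ref{lattice}(b). Third, by Proposition \ref{facts}(c) and (d), every permutation of the $b_i$ extends to an automorphism of $K$ over $k$, and such an automorphism takes hulls to hulls.

One might expect the hull of $\lambda_1X_1+\cdots+\lambda_hX_h$ to contain all the $X_j$. For suitable coefficients it is instead free from each of them.

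\begin{prop}\label{key}
There is an uncountable set $\Xi\subseteq k^h$ with the following properties.
\begin{enumerate}
\item Any $h$ distinct elements of $\Xi$ are linearly independent.
\item For $\lambda\in\Xi$ and $1\leq j\leq h$, the hull of $\lambda_1X_1+\cdots+\lambda_hX_h$ is free from $[b_j]$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k_0\subseteq k$ be a countable algebraically closed field over which $\bG$, $\bT$, $V$ and the set $\Omega$ of Lemma \ref{dominant} are defined. Since $T$ is Zariski dense in $\bT$ and $k$ is $\aleph_1$-saturated, we can choose by transfinite induction uncountably many $k$-points $t$ of $T^{m+1}$ which are Zariski generic in $\bT^{m+1}$ and free over $k_0$. Let $\Xi$ consist of the corresponding vectors $(\lambda_1(t),\ldots,\lambda_h(t))$. As $h\leq m$, the second part of Lemma \ref{relation} gives (a).

For (b), fix one of these points $t$ and a generic $g\in G$. Each $t_jg$ is generic in $G$. Put $y_j=\chi(t_jg)$ and
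$$E=[y_1,\ldots,y_h],\qquad E'=[y_{h+1},\ldots,y_{m+1}],\qquad Z=E\cap E'.$$
By Lemmas \ref{count} and \ref{lattice}, these are balanced subfields of $[g]$. By Lemma \ref{relation},
$$\sum_{j\leq h}\lambda_j(t)\tr_V(t_jg)=-\sum_{j>h}\lambda_j(t)\tr_V(t_jg)\ \in Z.$$
By Lemma \ref{dominant}, any $h$ of the $y_j$ are free. The subfield $E'$ is generated by $m+1-h\leq h-1$ of them. Hence $E'$, and with it $Z$, is free from $[y_j]$ for each $j\leq h$.

Furthermore $\delta(E)=\dim E=hr$, so $y_1,\ldots,y_h$ are independent. By Proposition \ref{facts}(c) and (d), some automorphism over $k$ sends $y_j$ to $\chi(b_j)$ for all $j\leq h$. It takes $Z$ to a balanced subfield $Z'$ of $[\chi(b_1),\ldots,\chi(b_h)]$ which contains $\sum_{j\leq h}\lambda_j(t)X_j$ and is free from each $[\chi(b_j)]$. Finally, $b_j$ is free from $[\chi(b_1),\ldots,\chi(b_h)]$ over $[\chi(b_j)]$. So $Z'$ is free from $[b_j]$.
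\end{proof}

\begin{defn}
Let $u$ and $w$ be disjoint trace sums. We say that $u$ \emph{absorbs} $w$ if $d(u+w)=d(u)$. A trace sum is \emph{idempotent} if it absorbs a disjoint copy of itself.
\end{defn}

Part (b) of the next lemma is modelled on the Kaimanovich--Vershik inequality for the entropy of sums of independent random variables.

\begin{lem}\label{absorb}
Let $u$, $v$ and $w$ be disjoint trace sums.
\begin{enumerate}
\item We have $d(u+w)\geq d(u)$, with equality if and only if $\hull{u+w}$ is free from $\hull{w}$.
\item If $u$ absorbs $w$, then so does $u+v$.
\item A linear combination of disjoint idempotent trace sums is idempotent.
\item For $\lambda\in\Xi$, the trace sum $x=\lambda_1X_1+\cdots+\lambda_hX_h$ is idempotent.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The subfield $\hull{u+w}\hull{w}=\hull{u}\hull{w}$ has dimension $d(u)+d(w)$.

(b) The subfields $\hull{u+w}\hull{v}$ and $\hull{u+v}\hull{w}$ both contain $\hull{u+v+w}$, and together they generate $\hull{u}\hull{v}\hull{w}$. Comparing transcendence degrees, we get
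$$d(u+v+w)-d(u+v)\leq d(u+w)-d(u)=0.$$
The left hand side is non-negative by (a).

(c) Multiplying by a non-zero scalar does not change hulls. If $u$ and $v$ are idempotent and $u',v'$ are copies on new indices, then by (b) the sum $u+v$ absorbs $u'$, and $u+v+u'$ absorbs $v'$.

(d) By (a) and Proposition \ref{key}, the sum $x-\lambda_jX_j$ absorbs $\lambda_jX_j$. By symmetry it absorbs $\lambda_jX_{h+j}$. By (b), so does $x+\sum_{i<j}\lambda_iX_{h+i}$. Taking $j=1,\ldots,h$ in turn shows that $x$ absorbs $\sum_j\lambda_jX_{h+j}$.
\end{proof}

\section{Definable Subgroups of Linear Algebraic Groups}

In this section we attach an algebraic group to an idempotent trace sum and show that it is a vector group. The theorems of the introduction will follow quickly.

\subsection{The Group of an Idempotent Trace Sum}
We keep the assumptions of Section \ref{subsec-sums}. By Lemma \ref{absorb}(d) there is a non-zero idempotent trace sum
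$$x=\kappa_1X_1+\cdots+\kappa_hX_h.$$
Put $z=d(x)$. We have $z\geq1$ because $x\notin k$. Let $x'$ be a disjoint copy of $x$.

\begin{lem}\label{group}
There are a connected commutative algebraic group $\bH$ over $k$ of dimension $z$ and points $a,a'\in\bH$ with
$$[a]=\hull{x},\qquad[a']=\hull{x'},\qquad[a+a']=\hull{x+x'}.$$
\end{lem}

\begin{proof}
Let $x''$ be a third disjoint copy, and consider the hulls of the seven non-empty sums of $x$, $x'$ and $x''$. They all have dimension $z$ by Lemma \ref{absorb}(b). In a collinear triple, each sum is a linear combination of the other two. Every other triple spans the same $\mathbb Q$-vector space as $x,x',x''$, so its hulls generate $\hull{x}\hull{x'}\hull{x''}$, which has dimension $3z$. Thus Theorem \ref{configuration} applies.
\end{proof}

Choose pairwise disjoint copies $x_1,x_1',\ldots,x_h,x_h'$ of $x$. Applying automorphisms over $k$ to $(a,a')$, we obtain $a_j,a_j'\in\bH$ with
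$$[a_j]=\hull{x_j},\qquad[a_j']=\hull{x_j'},\qquad[a_j+a_j']=\hull{x_j+x_j'}.$$
Then $\bar a=(a_1,\ldots,a_h)$ and $\bar a'=(a_1',\ldots,a_h')$ are free Zariski generic points of $\bH^h$. For $\lambda\in\Xi$ put
$$u_\lambda=\lambda_1x_1+\cdots+\lambda_hx_h.$$

\begin{lem}\label{subgroups}
For each $\lambda\in\Xi$ there is a connected closed subgroup $\bN_\lambda\leq\bH^h$, defined over $k$, with the following properties.
\begin{enumerate}
\item The image of $\bar a$ in $\bH^h/\bN_\lambda$ generates the subfield $\hull{u_\lambda}$.
\item The first projection maps $\bN_\lambda$ onto $\bH$.
\item For any $h$ distinct elements $\lambda$ of $\Xi$, the groups $\bN_\lambda$ have finite intersection.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Write $u=u_\lambda$ and $u'=\sum_j\lambda_jx_j'$. Then
$$\hull{u}\subseteq[\bar a],\qquad\hull{u'}\subseteq[\bar a'],\qquad\hull{u+u'}\subseteq[\bar a+\bar a'].$$
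By Lemma \ref{absorb}(c), these three hulls have the same dimension $e$. They all lie in $M=\hull{u}\hull{u'}$, which has dimension $2e$. So over $M$, each of $\bar a$, $\bar a'$ and $\bar a+\bar a'$ has transcendence degree at most $hz-e$, while any two of them together have transcendence degree $2hz-2e$. Hence each has transcendence degree exactly $hz-e$, and they are pairwise free over $M$.

By Lemma \ref{ziegler} for the pure field $K$, the Zariski loci of $\bar a$ and $\bar a'$ over $M$ are cosets of one connected closed subgroup $\bN_\lambda$ of dimension $hz-e$. The first locus is defined over $\hull{u}$, since $\bar a$ has the same transcendence degree over $\hull{u}$ as over $M$. Likewise the second is defined over $\hull{u'}$. So $\bN_\lambda$ is defined over $\hull{u}\cap\hull{u'}=k$. The image of $\bar a$ in $\bH^h/\bN_\lambda$ is defined over $\hull{u}$ and has transcendence degree $e$, so it generates $\hull{u}$.

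(b) Relabel the $b_i$ and $X_i$ by pairs of indices so that $x_j=\sum_i\kappa_iX_{ij}$. Then
$$u_\lambda=\sum_i\kappa_iw_i,\qquad\text{where } w_i=\sum_j\lambda_jX_{ij}.$$
The hull $\hull{w_i}$ lies in $F_i=[b_{i1},\ldots,b_{ih}]$, and it is free from $[b_{i1}]$ by Proposition \ref{key}(b). As $F_1,\ldots,F_h$ are free, $\hull{w_1}\cdots\hull{w_h}$ is free from $[b_{11},\ldots,b_{h1}]$. In particular, $\hull{u_\lambda}$ is free from $\hull{x_1}=[a_1]$. By (a), the homomorphism $\bH^h\to(\bH^h/\bN_\lambda)\times\bH$ given by the quotient map and the first projection is dominant. So it is surjective, which gives (b).

(c) By Proposition \ref{key}(a), each $x_j$ is a linear combination of the $h$ given sums $u_\lambda$. So their hulls generate $[\bar a]$. By (a), the point $\bar a$ is algebraic over its image in $\prod_\lambda\bH^h/\bN_\lambda$. Thus the homomorphism from $\bH^h$ to this product has finite kernel.
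\end{proof}

\begin{prop}\label{vector}
The group $\bH$ is isomorphic over $k$ to the vector group $(K^z,+)$.
\end{prop}

\begin{proof}
Let $\bU$ be the largest vector subgroup of $\bH^h$. As the characteristic is zero, $\bH^h/\bU$ is a semiabelian variety. Such a variety has only countably many connected closed subgroups. Indeed, each of them is the Zariski closure of its torsion points, so all of them are defined over one countable field.

Since $\Xi$ is uncountable, there are $h$ distinct elements $\lambda\in\Xi$ for which the groups $\bN_\lambda+\bU$ are equal to one and the same group $\bP$. For these $\lambda$, the group $\bP/\bN_\lambda$ is a quotient of $\bU$ and hence a vector group. By Lemma \ref{subgroups}(c), the homomorphism $\bP\to\prod_\lambda\bP/\bN_\lambda$ has finite kernel. So the connected commutative group $\bP$ is affine and contains no non-trivial torus, which means that it is a vector group. By Lemma \ref{subgroups}(b), the group $\bH$ is a quotient of $\bP$.
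\end{proof}

\subsection{Zariski Dense Subgroups and Linear Groups}

\begin{thm}\label{thm-dense}
Let $\bG$ be an almost simple algebraic group of type $A_r$, $B_r$, $C_r$, $D_r$ or $G_2$, and let $G\leq\bG$ be a Zariski dense definable subgroup. Then $G=\bG$.
\end{thm}

\begin{proof}
We may replace $\bG$ by its simply connected cover, and $G$ by the smallest definable subgroup of finite index in its preimage. By Observation \ref{few-weights}, we are then in the situation studied above. By Proposition \ref{vector}, we can regard the points $a,a'$ of Lemma \ref{group} as elements of $K^z$.

The subfields $[a]$, $[a']$ and $[a+a']$ are balanced of dimension $z$, and any two of them generate the balanced subfield $\hull{x}\hull{x'}$ of dimension $2z$. So $a$, $a'$ and $a+a'$ are pairwise independent. We apply Lemma \ref{ziegler}, now to $K$ with its full structure. It shows that $a$ is generic in a $k$-definable coset of a definable subgroup of $K^z$. By Proposition \ref{facts}(e) this coset is an affine subspace, and it is given by equations over $k$ because $k$ is an elementary substructure. As $\td(a/k)=z$, the coset is all of $K^z$. Therefore
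$$z\rk K=\rk(a/k)=\rho\,\delta([a])=\rho z.$$
So $\rho=\rk K$ and $\rk G=D\rk K=\rk\bG$. Thus $G$ has finite index in $\bG$. But $\bG$ is generated by its root subgroups, which are divisible, so it has no proper subgroup of finite index.
\end{proof}

The passage to arbitrary linear groups uses the absence of unipotent elements, in the manner of \cite{Po1}.

\begin{thm}\label{thm-linear}
Let $G\leq\GL_n(K)$ be definable and let $\bG$ be the identity component of its Zariski closure. Suppose that $\bG$ has no simple quotient of type $F_4$, $E_6$, $E_7$ or $E_8$, as is always the case for $n\leq25$. Then $G$ contains $[\bG,\bG]$.
\end{thm}

\begin{proof}
A simple quotient of one of the four types would give a subgroup of that type in a Levi factor of $\bG$. Such groups have no non-trivial representation of dimension less than $26$. This explains the case $n\leq25$.

Replacing $G$ by $G\cap\bG$, we can assume that $G$ is dense in $\bG$. The connected closed subgroups contained in $G$ generate a connected closed subgroup, which is normalized by $G$ and hence by $\bG$. After dividing by it, we can assume that $G$ contains no non-trivial connected closed subgroup. We have to show that $\bG$ is then commutative.

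A non-trivial unipotent element of $G$ would lie in a closed subgroup isomorphic to $(K,+)$, and this subgroup would be contained in $G$ by Proposition \ref{facts}(e). So $G$ has no such elements. By the Lie--Kolchin theorem, every solvable subgroup of $G$ is therefore virtually abelian.

Suppose that $\bG$ is not solvable. Its quotient by the largest solvable normal subgroup is a non-trivial product of adjoint simple groups $\bS_i$. By Theorem \ref{thm-dense}, the group $G$ maps onto each $\bS_i$. The $\bS_i$ are non-abelian and simple as abstract groups, so the image of $G$ in their product is isomorphic to a product of some of them. In particular it contains a copy of a Borel subgroup of some $\bS_i$. The preimage of this subgroup in $G$ is solvable and not virtually abelian, a contradiction.

So $\bG$ is solvable. Then $[G,G]$ consists of unipotent elements and is trivial. Hence $\bG$ is commutative.
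\end{proof}

\begin{cor}\label{cor-simple}
Let $G\leq\GL_n(K)$ be an infinite simple definable subgroup which is not Zariski closed. Then $n\geq26$, and $G$ is definably isomorphic to a Zariski dense subgroup of a simple algebraic group of type $F_4$, $E_6$, $E_7$ or $E_8$. Its Morley rank is divisible by $13$, $13$, $19$ or $31$, respectively.
\end{cor}

\begin{proof}
The Zariski closure $\bG$ of $G$ is connected and perfect. So the conclusion of Theorem \ref{thm-linear} fails, and $\bG$ has a simple quotient $\bS$ of one of the four types. In particular $n\geq26$. As $G$ is simple, it embeds in $\bS$ with dense image. Lemma \ref{torus} holds for every type, and we apply it to the preimage of $G$ in the simply connected cover of $\bS$. It shows that $h+1$ divides $\rk G$. The four Coxeter numbers are $12$, $12$, $18$ and $30$.
\end{proof}

Together with Poizat's theorem in positive characteristic \cite{Po1}, this proves Conjecture~A for the definable subgroups of $\GL_n$ with $n\leq25$ over any field of finite Morley rank.

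\begin{rem}\label{rem-exceptional}
The type of $\bG$ entered the proof of Theorem \ref{thm-dense} only through \eqref{eq-weights}. For $F_4$, $E_6$, $E_7$ and $E_8$ the smallest non-trivial representations have $25$, $27$, $56$ and $241$ distinct weights, while $2h-2$ equals $22$, $22$, $34$ and $58$. Whichever way the relation of Lemma \ref{relation} is cut in two, one side then involves at least $h$ characteristic polynomials, and the proof of Proposition \ref{key} breaks down. We do not know whether Theorem \ref{thm-dense} holds for these four types.
\end{rem}

\end{document}
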